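\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{againA}{Theorem \ref{th:curve}}
\newtheorem*{againB}{Theorem \ref{th:exponent}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\saw}[1]{(\!(#1)\!)}

\title{Charge density waves, sliding down the spanning tree:\\ the depinning exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A charge density wave is an elastic medium pulled by a constant force $F$ through a periodic potential with random phases. It is pinned below a threshold $F_c$ and slides above it. According to predictions going back to the 1990s, its velocity behaves like $(F-F_c)^{z/2}$, where $z$ is the growth exponent of loop-erased random walk.

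We prove this prediction for the automaton model of charge density waves in every dimension $d\ge2$. The exponent is $5/8$ for $d=2$. It is half the growth exponent for $d=3$, it is $1$ with a correction $|\log(F-F_c)|^{1/3}$ for $d=4$, and it is $1$ for $d\ge5$. These values follow from an exact formula for the whole velocity curve, in terms of the distance between two neighbouring sites in the uniform spanning forest.

\begin{center}\textbf{Keywords}\end{center}
Depinning transition, critical exponent, sand pile model, shot vector, uniform spanning forest.
\end{abstract}

\section{Introduction}

\subsection{Framework}

An elastic medium pulled through a disordered landscape stays at rest until the force reaches a threshold $F_c$. Fisher \cite{Fis85} proposed to treat this \emph{depinning transition} as a critical phenomenon, with a velocity vanishing like $(F-F_c)^\beta$. His example was the charge density wave (CDW), for which the landscape at each site is periodic and has a random phase.

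A renormalization group analysis by Narayan and Fisher \cite{NF92} gives $\beta=z/2$, where $z$ is a dynamic exponent, and an upper critical dimension equal to $4$. Simulations give $\beta\approx0.65$ in the plane \cite{MS93}. Narayan and Middleton \cite{NM94} related the automaton version of the model to sand piles, which points to $z=5/4$ in the plane through the work of Majumdar and Dhar \cite{MD92}. Fedorenko, Le Doussal and Wiese \cite{FLW08}, and then Wiese and Fedorenko \cite{WF19}, identified $z$ with the growth exponent of loop-erased random walk in every dimension, by field theory. These derivations of $\beta$ are not rigorous.

Exact results concern other geometries or other parts of the velocity curve. Kaspar and Mungan \cite{KM15} described the threshold state of a one-dimensional model. The update rule of the automaton is that of parallel chip firing, which is solved on cycles \cite{Dal06} and understood on complete and dense random graphs \cite{Lev11,KLT25}. On a general graph, a range in which the velocity equals $1/2$ is known \cite{WL26}. For the same rule on the square lattice, started from randomly dropped grains, the simulations of \cite{BCFV03} could not tell whether the transition is continuous. To our knowledge, the value of $\beta$ has not been proved on $\Z^d$ for any $d\ge2$. We determine it for the CDW automaton in all these dimensions.

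Our starting point is the method of Perrot and R\'emila \cite{PR13} for the fixed points of Kadanoff sand piles. They replace a configuration by its \emph{shot vector}, which counts the firings of each site, and reduce its equation to an \emph{averaging system}: take a mean, then round. Integrality leaves the configuration \emph{nearly determined}, with a choice only where the quantity to be rounded is already an integer, and the regular solutions are waves. We apply this idea in time instead of space (subsection \ref{ss:average}). The new observation is that the places where a choice remains organize into a spanning tree. For each irrational speed, this gives exactly one wave in each class of configurations (subsection \ref{ss:tree}). We then compute the force that sustains a typical wave (subsection \ref{ss:count}) and estimate it at low speed (subsection \ref{ss:tail}).

\subsection{Definition of the charge density wave automaton}

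Fix $d\ge2$. Let $V=(\Z/L\Z)^d$ be the torus of side $L\ge3$, with $n=L^d$ sites, $dn$ edges and origin $o$. We write $x\sim y$ for neighbours, $\delta_x$ for the indicator of $x$, and $\Delta\varphi(x)=\sum_{y\sim x}(\varphi(y)-\varphi(x))$.

Each site has a \emph{preferred phase} $\alpha_x$, uniform in $[0,1)$, and a \emph{pinning strength} $h_x$. All these variables are independent. The $h_x$ have a common integrable law with mean $\bar h$, and they may be constant.

\begin{definition}\label{def:cdw}
The CDW automaton with force $F\in\R$ is given by:
\begin{itemize}
\item \emph{configurations}. Functions $\varphi:V\to\R$ with $\varphi(x)\in\alpha_x+\Z$. The initial one is $\varphi_0=\alpha$.
\item \emph{transition rule}. A site $x$ is unstable when $\Delta\varphi_t(x)+F\ge h_x$. All unstable sites jump at once: $\varphi_{t+1}(x)=\varphi_t(x)+1$ if $x$ is unstable, and $\varphi_{t+1}(x)=\varphi_t(x)$ otherwise.
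\end{itemize}
Its \emph{velocity} is $v_L(F)=\lim_{t\to\infty}\varphi_t(x)/t$.
\end{definition}

Up to the choice of units, this is the strong pinning automaton of \cite{MS93,NM94}. Lemma \ref{lem:exists} shows that the limit exists and does not depend on $x$.

\subsection{Parallel chip firing}

A \emph{sand pile} is a vector $\sigma\in\Z^V$, and $|\sigma|=\sum_x\sigma(x)$ is its number of grains. In parallel chip firing, all sites holding at least $2d$ grains simultaneously give one grain to each neighbour. Let $u_t(x)$ be the number of firings of $x$ during the first $t$ steps. The vector $u_t$ is the shot vector, and the pile at time $t$ is $\sigma+\Delta u_t$.

The automaton of Definition \ref{def:cdw} is parallel chip firing started from
\begin{equation}\label{eq:sigmaF}
\sigma^F(x)=\lfloor\Delta\alpha(x)+F-h_x\rfloor+2d,
\end{equation}
with $\varphi_t=\alpha+u_t$. Indeed, $\Delta u_t(x)$ is an integer, so $x$ is unstable exactly when $\sigma^F(x)+\Delta u_t(x)\ge2d$.

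\subsection{Spanning forests and loop-erased walks}\label{ss:facts}

We use the following published results on uniform spanning trees.

\begin{itemize}
\item[(U1)] \cite{Pem91,BLPS01} The uniform spanning trees of large boxes of $\Z^d$, with free or wired boundary, converge locally to the same random forest $\U$. Its law is invariant under the symmetries of the lattice. It is almost surely connected for $d\le4$ and almost surely disconnected for $d\ge5$. Exactly one infinite simple path of $\U$, called a \emph{ray}, starts at each site. By Rayleigh monotonicity, the uniform spanning tree of the torus also converges locally to $\U$.
\item[(U2)] \cite{BP93,BLPS01} The uniform spanning tree of a finite graph contains a set $\gamma$ of edges with probability $\det(\Pi(e,e'))_{e,e'\in\gamma}$, where $\Pi$ is the orthogonal projection onto the gradients in the $\ell^2$ space of the edges. The same holds for $\U$, with the closure of the gradients of finitely supported functions.
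\item[(U3)] \cite{Wil96,BLPS01} A uniform spanning tree can be grown from its root by adding loop erasures of simple random walks, each stopped when it hits the current tree (Wilson's algorithm). For $d\ge3$ the algorithm with root at infinity produces $\U$. For $d\ge2$ the ray of the origin is the infinite loop-erased walk.
\end{itemize}

Let $B_R=\{x\in\Z^d:|x|<R\}$. Run two independent simple random walks from the origin until they leave $B_R$, and let $\mathrm{Es}(R)$ be the probability that the second one, from time $1$ on, avoids the loop erasure of the first. Let $M_R$ be the number of steps that the infinite loop-erased walk takes to leave $B_R$. For $d=2,3$, the \emph{growth exponent} $z=z_d$ is defined by $\E M_R=R^{z+o(1)}$.

\begin{itemize}
\item[(W1)] \cite{Ken00,Mas09,Law99,Shi18} The exponent exists, with $z_2=5/4$ and $1<z_3\le5/3$. Moreover $\mathrm{Es}(R)=R^{z-2+o(1)}$.
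\item[(W2)] \cite{BM10,Shi18} For $d=2,3$ and every $\varepsilon>0$, the probability that $M_R\notin[R^{z-\varepsilon},R^{z+\varepsilon}]$ decays faster than every power of $R$.
\item[(W3)] \cite{Law95,LSW19} For $d=4$, a simple random walk from the origin avoids an independent infinite loop-erased walk from the origin at times $1,\dots,k$ with probability $\asymp(\log k)^{-1/3}$.
\item[(W4)] \cite[Lemma 6.3.7]{LL10} A simple random walk from the origin leaves $B_R$ at any given site with probability $O(R^{1-d})$.
\end{itemize}
Here $\asymp$ means that the ratio stays between two positive constants. Numerically, $z_3\approx1.62$.

\subsection{Objectives}

Let $\Lambda$ be one plus the distance in $\U$ between the origin and its neighbour $e_1$, with $\Lambda=\infty$ if they lie in different trees. Define
\[
F_c=\bar h-d+d\,\E\Big[\frac1\Lambda\Big],
\qquad
\Psi(a)=2d\,\E\Big[\frac{\lfloor a\Lambda\rfloor}{\Lambda}\Big]\quad(0\le a\le1).
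\]
When $\Lambda=\infty$ the two ratios are read as $0$ and $a$. Our first result says that the force needed to slide at speed $a$ is $F_c+\Psi(a)$. With the convention $\sup\emptyset=0$, put
\begin{equation}\label{eq:v}
v(F)=\sup\{a\in[0,1]:F_c+\Psi(a)\le F\}.
\end{equation}

\begin{theorem}\label{th:curve}
As $L\to\infty$, $\sup_F|v_L(F)-v(F)|\to0$ in probability. The function $v$ is continuous, and $v(F)>0$ if and only if $F>F_c$.
\end{theorem}

The second result gives the depinning exponent.

\begin{theorem}\label{th:exponent}
As $f\downarrow0$,
\begin{equation}\label{eq:exponents}
\begin{aligned}
v(F_c+f)&=f^{5/8+o(1)} &&\text{for } d=2,\\
v(F_c+f)&=f^{z_3/2+o(1)} &&\text{for } d=3,\\
v(F_c+f)&\asymp f\,|\log f|^{1/3} &&\text{for } d=4,\\
v(F_c+f)&=\frac{(1+o(1))\,f}{2d\,\P(\Lambda=\infty)} &&\text{for } d\ge5.
\end{aligned}
\end{equation}
\end{theorem}

In the plane, $\E[1/\Lambda]$ is the looping rate $5/16$ (see \cite{KW16}), so that $F_c=\bar h-11/8$.

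\section{A wave runs through the forest}

We fix an irrational speed $a\in(0,1)$ and ask which piles move at least that fast. Subsections \ref{ss:average} and \ref{ss:tree} answer this exactly, by comparing a pile with one built from a spanning tree. Subsection \ref{ss:count} counts the grains of the latter, and subsection \ref{ss:tail} estimates the tail of $\Lambda$. The pieces are assembled in subsection \ref{ss:proofs}.

\subsection{Linking piles and waves in an averaging system}\label{ss:average}

Given a pile $\sigma$, define for $u\in\Z^V$
\[
\Phi u(x)=\Big\lfloor\frac{1}{2d}\Big(\sigma(x)+\sum_{y\sim x}u(y)\Big)\Big\rfloor .
\]
The firing condition $\sigma(x)+\Delta u_t(x)\ge2d$ reads $\Phi u_t(x)\ge u_t(x)+1$. The shot vector is therefore the orbit of $u_0=0$ under the averaging system
\[
u_{t+1}=\Theta u_t,\qquad \Theta u=\min\big(u+1,\max(u,\Phi u)\big).
\]
The map $\Theta$ commutes with the addition of integer constants. It is nondecreasing in $u$ and in $\sigma$, which is Middleton's no-passing property \cite{Mid92}.

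\begin{lemma}\label{lem:exists}
The limit $\operatorname{vel}(\sigma)=\lim_t u_t(x)/t\in[0,1]$ exists, does not depend on $x$, and is nondecreasing in $\sigma$.
\end{lemma}

\begin{proof}
The pile $\sigma+\Delta u_t$ has a constant number of grains, and its value at $x$ never falls below $\min(\sigma(x),0)$. Hence $\Delta u_t$ is bounded. The kernel of $\Delta$ consists of the constants, so $u_t$ is bounded modulo constants. Being an integer vector, it takes finitely many values modulo constants. Thus $u_{t+q}=u_t+p$ for some integers $p$ and $q\ge1$ and all large $t$. The last claim follows from the monotonicity of $\Theta$.
\end{proof}

In particular $v_L(F)=\operatorname{vel}(\sigma^F)$ is nondecreasing in $F$.

The \emph{wave} of speed $a$ and profile $\psi\in\R^V$ is the sequence $w_t=\lfloor\psi+at\rfloor$. Such sequences also occur in periodic scheduling, in connection with circular colourings \cite{YZ05}. We attach two piles to a profile:
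\[
S^-\psi(x)=\sum_{y\sim x}\lceil\psi(x)-\psi(y)+a\rceil,
\qquad
S^+\psi(x)=\sum_{y\sim x}\big(\lfloor\psi(x)-\psi(y)+a\rfloor+1\big).
\]
For every $k\in\Z^V$ they satisfy
\begin{equation}\label{eq:shift}
S^\pm(\psi-k)=S^\pm\psi+\Delta k .
\end{equation}

\begin{lemma}\label{lem:wave}
If $\sigma\ge S^-\psi$ at every site, then $\operatorname{vel}(\sigma)\ge a$. If $\sigma<S^+\psi$ at every site, then $\operatorname{vel}(\sigma)\le a$.
\end{lemma}

\begin{proof}
For real $s$ and $r$ we have $\lfloor r\rfloor\le\lfloor s+r\rfloor-\lfloor s\rfloor\le\lceil r\rceil$. Take $s=\psi(y)+at$ and $r=\psi(x)-\psi(y)+a$, and sum over $y\sim x$:
\[
S^+\psi(x)-2d\;\le\;2d\,w_{t+1}(x)-\sum_{y\sim x}w_t(y)\;\le\;S^-\psi(x).
\]
Note also that $w_t\le w_{t+1}\le w_t+1$.

If $\sigma\ge S^-\psi$, the right inequality gives $w_{t+1}\le\Phi w_t$, hence $w_{t+1}\le\Theta w_t$. By induction $u_t\ge w_t-\max w_0$, and so $\operatorname{vel}(\sigma)\ge a$.

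If $\sigma<S^+\psi$, the left inequality gives $2d\,(w_{t+1}(x)+1)>\sigma(x)+\sum_{y\sim x}w_t(y)$. Then $w_{t+1}\ge\Phi w_t$, hence $w_{t+1}\ge\Theta w_t$. By induction $u_t\le w_t-\min w_0$, and so $\operatorname{vel}(\sigma)\le a$.
\end{proof}

\begin{remark}
Call a neighbour $y$ a \emph{tie} for $x$ when $\psi(x)-\psi(y)+a\in\Z$. The number of ties for $x$ is $S^+\psi(x)-S^-\psi(x)$. A pile that satisfies both conditions of Lemma \ref{lem:wave} at $x$ is thus nearly determined there, in the sense of \cite{PR13}: it has one possible value for each tie. Since $a$ is irrational, one cannot return to a site by following ties. This suggests building profiles from trees.
\end{remark}

\subsection{One wave for each spanning tree \dots}\label{ss:tree}

Fix an ordering of the neighbours of each site. Let $T$ be a spanning tree of the torus, rooted at $o$. Let $\tau_T(x)$ be the distance from $x$ to $o$ in $T$, and put $\psi_T=-a\tau_T$. Then
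\[
\psi_T(x)-\psi_T(y)+a=a\,(\tau_T(y)-\tau_T(x)+1),
\]
so the set of ties for $x$ is
\[
P_T(x)=\{y\sim x:\tau_T(y)=\tau_T(x)-1\}.
\]
This set is empty for $x=o$. Otherwise it contains the parent of $x$, and we let $r_T(x)\in\{0,\dots,|P_T(x)|-1\}$ be the rank of the parent in it. With $r_T(o)=0$, define
\[
\sigma_T=S^-\psi_T+r_T .
\]
By construction,
\begin{equation}\label{eq:exact}
S^-\psi_T\le\sigma_T<S^+\psi_T\ \text{ on } V\setminus\{o\},
\qquad
S^-\psi_T(o)=\sigma_T(o)=S^+\psi_T(o).
\end{equation}
For $a<1/n$ the map $T\mapsto\sigma_T$ is, away from the root, the burning bijection of Majumdar and Dhar \cite{MD92}. We show that it remains a bijection at every irrational speed. Its target is the group $K=\Z^V/(\Delta\Z^V+\Z\delta_o)$.

\begin{proposition}\label{prop:tree}
For every pile $\sigma$ there is exactly one spanning tree $T$ such that $\sigma$ and $\sigma_T$ have the same class in $K$. If $|\sigma|\ge|\sigma_T|$ then $\operatorname{vel}(\sigma)\ge a$. Otherwise $\operatorname{vel}(\sigma)\le a$.
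\end{proposition}

\begin{proof}
The order of $K$ is the determinant of the reduced Laplacian, which is the number of spanning trees by the matrix-tree theorem. For the first claim it is therefore enough to show that distinct trees give distinct classes.

Suppose that $\sigma_T=\sigma_{T'}+\Delta k$ on $V\setminus\{o\}$, where $k\in\Z^V$ and, without loss of generality, $k(o)=0$. Put $\psi=\psi_T$ and $\psi'=\psi_{T'}-k$. Both vanish at $o$. By \eqref{eq:shift} and \eqref{eq:exact},
\begin{equation}\label{eq:both}
S^-\psi\le\sigma_T<S^+\psi'\quad\text{on } V\setminus\{o\}.
\end{equation}
Assume that $\max(\psi-\psi')>0$. Among the maximizers choose $x$ with $\tau_{T'}(x)$ minimal. Then $x\ne o$. For $y\sim x$, the numbers $r=\psi(x)-\psi(y)+a$ and $r'=\psi'(x)-\psi'(y)+a$ satisfy $r\ge r'$. If $r'$ is an integer, then $\tau_{T'}(y)=\tau_{T'}(x)-1$, so $y$ is not a maximizer and $r>r'$. In all cases $\lceil r\rceil\ge\lfloor r'\rfloor+1$. Summing over $y$ gives $S^-\psi(x)\ge S^+\psi'(x)$, which contradicts \eqref{eq:both}.

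Hence $\psi\le\psi'$, and exchanging the two trees gives $\psi=\psi'$. This says that $a(\tau_T-\tau_{T'})=k$. As $a$ is irrational, $\tau_T=\tau_{T'}$ and $k=0$. It follows that $r_T=r_{T'}$, so every site has the same parent in both trees.

For the second claim, write $\sigma=\sigma_T+\Delta k+j\delta_o$, where $j=|\sigma|-|\sigma_T|$. By \eqref{eq:shift} and \eqref{eq:exact}, we have $\sigma\ge S^-(\psi_T-k)$ everywhere if $j\ge0$, and $\sigma<S^+(\psi_T-k)$ everywhere if $j<0$. Lemma \ref{lem:wave} concludes.
\end{proof}

The random phases of the model make this tree exactly uniform.

\begin{lemma}\label{lem:uniform}
For each $F$, the tree that Proposition \ref{prop:tree} associates with $\sigma^F$ is a uniform spanning tree. Moreover $|\sigma^F|/n\to F-\bar h+2d-\frac12$ in probability as $L\to\infty$.
\end{lemma}

\begin{proof}
Condition on the pinning strengths. Let $H\subset\R^V$ be the space of vectors with sum zero. The Laplacian induces a continuous surjective homomorphism of compact groups from $(\R/\Z)^V$ to $H/\Delta\Z^V$. So $\Delta\alpha$ follows the Haar measure of the second group, and this law is invariant under adding any $k\in H\cap\Z^V$. Adding $k$ to $\Delta\alpha$ in \eqref{eq:sigmaF} adds $k$ to $\sigma^F$. Every class of $K$ contains such a $k$, so the class of $\sigma^F$ is uniform in $K$. This proves the first claim.

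Reduction modulo $1$ is a continuous surjective homomorphism from $H/\Delta\Z^V$ to $(\R/\Z)^{V\setminus\{o\}}$. Hence the fractional parts of the numbers $\Delta\alpha(x)+F-h_x$, for $x\ne o$, are independent and uniform. Since $\sum_x\Delta\alpha(x)=0$, the second claim follows from the law of large numbers.
\end{proof}

\subsection{\dots whose grains can be counted \dots}\label{ss:count}

Let $\saw{s}=s-\lfloor s\rfloor-\frac12$ for $s\notin\Z$, and $\saw{s}=0$ for $s\in\Z$. This function is odd and bounded by $\frac12$. For every real $s$,
\begin{equation}\label{eq:saw}
\tfrac12\big(\lceil s\rceil+\lfloor s\rfloor+1\big)=s+\tfrac12-\saw{s}.
\end{equation}

\begin{proposition}\label{prop:count}
If $T$ is a uniform spanning tree of the torus, then, in probability as $L\to\infty$,
\[
\frac{|\sigma_T|}{n}\longrightarrow d-\frac12+d\,\E\Big[\frac1\Lambda\Big]+\Psi(a).
\]
\end{proposition}

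The two estimates needed in the proof are stated inside it and proved just after.

\begin{proof}
For $x\neq o$ put $\xi_x=r_T(x)-\frac12(|P_T(x)|-1)$, so that
\[
\sigma_T(x)=\tfrac12\big(S^-\psi_T(x)+S^+\psi_T(x)\big)-\tfrac12+\xi_x .
\]
Consider the even function $g(j)=\saw{a(j+1)}-\saw{a(j-1)}$. For an edge $e=xy$ of the torus, let $g_e(T)=g(\tau_T(y)-\tau_T(x))$. We sum over the sites, apply \eqref{eq:saw}, and group the two orientations of each edge:
\begin{equation}\label{eq:total}
|\sigma_T|=2dna+dn-\frac{n-1}{2}+\sum_{x\ne o}\xi_x-\sum_e g_e(T).
\end{equation}
Given $\tau_T$, the parents are independent and uniform in the sets $P_T(x)$. The $\xi_x$ are then independent, centred and bounded, so their sum is $o(n)$ in probability.

Let $\Lambda_e$ be one plus the distance in $T$ between the ends of $e$, and write
\[
g_e(T)=\frac{2\saw{a\Lambda_e}}{\Lambda_e}+X_e(T).
\]
Then $|X_e|\le2$. If $e\in T$, then $\Lambda_e=2$ and $g_e=\saw{2a}$, so $X_e=0$.

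\begin{lemma}\label{lem:local}
$\frac1n\sum_e 2\saw{a\Lambda_e}/\Lambda_e\to2d\,\E[\saw{a\Lambda}/\Lambda]$ in probability, the ratio being $0$ when $\Lambda=\infty$.
\end{lemma}

\begin{lemma}\label{lem:cancel}
$\frac1n\sum_e X_e\to0$ in probability.
\end{lemma}

By these lemmas and \eqref{eq:total}, $|\sigma_T|/n$ tends to $d-\frac12+2d\,\E[a-\saw{a\Lambda}/\Lambda]$. As $a$ is irrational, the quantity inside the expectation equals $(\lfloor a\Lambda\rfloor+\frac12)/\Lambda$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:local}]
Fix $\ell$. The number of edges with $\Lambda_e=\ell$ is the sum of the indicators of $\{\gamma\subset T\}$ over the simple paths $\gamma$ with $\ell-1$ edges and adjacent ends. By (U1), its mean is $(d\,\P(\Lambda=\ell)+o(1))\,n$. For edge-disjoint paths the indicators have nonpositive covariance, by (U2) and Fischer's inequality for positive semidefinite matrices. Only $O(n)$ pairs of paths share an edge, so the variance is $O(n)$.

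This handles the terms with $\Lambda_e\le r$, for any fixed $r$. The other terms contribute at most $dn/r$ in absolute value, and we let $r\to\infty$.
\end{proof}

The second lemma rests on the fact that $g$ telescopes when a missing edge slides around a cycle. Grouping trees by spanning subgraphs with one cycle is a device used in \cite{LP14} for the stationary density of sand piles.

\begin{proof}[Proof of Lemma \ref{lem:cancel}]
Put $Z=\sum_eX_e$ and fix an integer $k$. Write coordinates in $\{0,\dots,L-1\}$, and let $W$ be the set of sites with a coordinate divisible by $k$. It contains $o$. The components of $V\setminus W$, called cells, have at most $k^d$ sites. Let $A$ be the smallest subtree of $T$ containing $W$, and let $|A|$ be its number of sites. Given $A$, the tree $T$ is uniform among the spanning trees that contain $A$.

\emph{Step 1: the conditional variance.} Given $A$, the only constraint on the parents of the other sites is that they create no cycle. Such a cycle would lie in a single cell, so the choices made in different cells are independent. An edge $e$ meets at most one cell, and $X_e$ is determined by $A$ and the parents in that cell. Hence $\operatorname{Var}(Z\mid A)\le C(d,k)\,n$.

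\emph{Step 2: the conditional mean.} We claim that
\begin{equation}\label{eq:mean}
\big|\E[Z\mid A]\big|\le4d\,|A| .
\end{equation}
Group the pairs $(T,e)$ with $T\supset A$ and $e\notin T$ according to the graph $G=T\cup\{e\}$. This graph has a unique cycle, of length $\ell$ say. The pairs in its group are the $(G\setminus\{e\},e)$, where $e$ is an edge of the cycle that is not in $A$. All of them have $\Lambda_e=\ell$.

If two sites of the cycle belong to $A$, then one of the two arcs between them is contained in $A$, because $A$ is connected. So the edges of the cycle outside $A$ form a walk $y_0,\dots,y_j$ of one of two kinds:
\begin{itemize}
\item[(i)] the whole cycle, where we take $y_0=y_j$ to be its site nearest to $o$ in $G$;
\item[(ii)] a path with both ends in $A$ and no other site in $A$.
\end{itemize}
In both cases the depths $\tau(y_0)$ and $\tau(y_j)$ are the same for all trees of the group. Let $c=\tau(y_j)-\tau(y_0)$. When the edge $y_iy_{i+1}$ is removed, its ends have depths $\tau(y_0)+i$ and $\tau(y_j)+j-i-1$. The sum of $X_e$ over the group is therefore
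\[
\sum_{i=0}^{j-1}g(c+j-1-2i)-\frac{2j\saw{a\ell}}{\ell}
=\saw{a(c+j)}-\saw{a(c-j)}-\frac{2j\saw{a\ell}}{\ell}.
\]
In case (i) we have $c=0$ and $j=\ell$, and this sum vanishes. In case (ii) it is at most $2$ in absolute value, since $j\le\ell$. A group of kind (ii) contains a pair $(T,e)$ with $e$ incident to $A$. The number of these groups is thus at most $2d|A|$ times the number of trees containing $A$. This proves \eqref{eq:mean}.

\emph{Step 3: the size of $A$.} Fix an integer $r$. For $L\ge k$, at most $2d(2r+1)n/k$ sites are within $\ell^\infty$ distance $r$ of $W$. Any other site of $A$ lies on a path of $T$ between two sites of $W$. It is then the start of two edge-disjoint paths of $T$ that reach $\ell^\infty$ distance $r$. By (U1), the probability of this local event tends to its probability $\pi_r$ in $\U$. Also $\pi_r\to0$ as $r\to\infty$, because only one ray starts at the origin.

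The three steps give
\[
\limsup_{L\to\infty}\frac{\E|Z|}{n}\le4d\Big(\frac{2d(2r+1)}{k}+\pi_r\Big).
\]
Let $k\to\infty$, and then $r\to\infty$.
\end{proof}

\subsection{\dots from the length of one cycle}\label{ss:tail}

Only the values $\Lambda\ge1/a$ contribute to $\Psi(a)$, so slow sliding is governed by the tail of $\Lambda$. The exponent below was predicted in \cite{MDM92,DD97}. For $d=2$ the estimate is known, in a sharper form, from Barlow, Croydon and Kumagai \cite{BCK21}. We give one proof that covers both $d=2$ and $d=3$.

\begin{proposition}\label{prop:tail}
As $\ell\to\infty$, we have $\P(\Lambda\ge\ell)=\ell^{\,1-2/z+o(1)}$ for $d=2,3$, and $\P(\Lambda\ge\ell)\asymp(\log\ell)^{-1/3}$ for $d=4$. For $d\ge5$, we have $\P(\Lambda=\infty)>0$.
\end{proposition}

\begin{proof}
\emph{Dimensions $2$ and $3$.} For a path $\gamma$ from $0$ to $e_1$, let $D(\gamma)=\max_{x\in\gamma}|x|$. Let $D$ be this radius for the path that joins the two sites in $\U$. We first show that
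\begin{equation}\label{eq:radius}
\P(D\ge r)=r^{z-2+o(1)}.
\end{equation}

Let $\U_R$ be the uniform spanning tree of $\Z^d$ with the complement of $B_R$ contracted to one vertex. Let $p(R)$ be the probability that its path from $0$ to $e_1$ uses that vertex. Apply Wilson's algorithm with this vertex as root, first from $0$ and then from $e_1$. By symmetry of the first step, $p(R)$ differs from $\mathrm{Es}(R)$ by at most the probability that the two walks leave $B_R$ at the same site. By (W4) this is $O(1/R)$. Since $z>1$, (W1) gives $p(R)=R^{z-2+o(1)}$.

Lemma \ref{lem:wired}, in the appendix, states that every simple path $\gamma$ from $0$ to $e_1$ in $B_R$ satisfies
\[
\big(1-C(D(\gamma)/R)^d\big)\,\P(\gamma\subset\U)\le\P(\gamma\subset\U_R)\le\P(\gamma\subset\U).
\]
Summing the right inequality over all these paths gives $\P(D\ge R)\le p(R)$, the upper bound in \eqref{eq:radius}. Summing the left one over the paths with $D(\gamma)<r$, where $r\le R$, gives
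\[
\P(D\ge r)\ge p(R)-CR^{-d}\,\E[D^d;\,D<r].
\]
By the upper bound, the expectation is at most $r^{d+z-2+o(1)}$. Take $R=r^{1+\varepsilon}$. The ratio of the subtracted term to $p(R)$ is then at most $r^{-\varepsilon(d+z-2)+o(1)}$, which tends to $0$. Hence $\P(D\ge r)\ge r^{(1+\varepsilon)(z-2)+o(1)}$ for every $\varepsilon>0$, and \eqref{eq:radius} follows.

We now pass from radius to length. The path from $0$ to $e_1$ consists of the rays of these two sites, up to the point where they merge. Let $M_r$ and $M'_r$ be the numbers of steps these rays take to leave $B_r$ and $e_1+B_r$ respectively. Both satisfy (W2). If $D<r$, then $\Lambda\le1+M_r+M'_{r+1}$. If $D\ge r$, then $\Lambda\ge\min(M_r,M'_{r-1})$. For every $\varepsilon>0$ we obtain
\[
\P(\Lambda\ge r^{z+\varepsilon})-O(r^{-2})\le\P(D\ge r)\le\P(\Lambda\ge r^{z-\varepsilon})+O(r^{-2}).
\]
Together with \eqref{eq:radius}, this gives $\P(\Lambda\ge\ell)=\ell^{(z-2)/z+o(1)}$.

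\emph{Dimension $4$.} Let $\omega$ and $\omega'$ be independent simple random walks from $0$. Let $\eta$ be the loop erasure of $\omega$, and let $\kappa\ge1$ be the first positive time at which $\omega'$ is on $\eta$. By (U3), we may take the path of $\U$ from $0$ to the uniform neighbour $\omega'_1$ to consist of $\eta$ up to the site $\omega'_\kappa$ and of the loop erasure of $\omega'[1,\kappa]$. By symmetry we may define $\Lambda$ from this path.

A walk in $\Z^4$ visits $B_r$ after time $r^5$ with probability at most $\sum_{j\ge r^5}Cr^4j^{-2}=O(1/r)$. Suppose that neither walk does so. If $\kappa<r$, then $\omega'_\kappa\in B_r$, so $\eta$ reaches this site within $r^5$ steps and $\Lambda<2r^5$. If $\kappa>r^5$, then $\omega'_\kappa\notin B_r$ and $\Lambda\ge r$. Therefore
\[
\P(\Lambda\ge2r^5)\le\P(\kappa\ge r)+O(1/r),
\qquad
\P(\Lambda\ge r)\ge\P(\kappa>r^5)-O(1/r),
\]
and (W3) gives the claim.

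\emph{Dimensions $5$ and more.} If $\Lambda$ were almost surely finite, then by symmetry all pairs of neighbours would be joined in $\U$. The forest would be connected, contrary to (U1).
\end{proof}

\subsection{Proofs of Theorem \ref{th:curve} and Theorem \ref{th:exponent}}\label{ss:proofs}

From now on $a$ varies. The ratio $\lfloor a\Lambda\rfloor/\Lambda$ vanishes when $\Lambda<1/a$, and otherwise lies between $a/2$ and $a$. Hence, for all $a\in(0,1]$,
\begin{equation}\label{eq:psi}
d\,a\,\P(\Lambda\ge1/a)\le\Psi(a)\le2d\,a\,\P(\Lambda\ge1/a).
\end{equation}

\begin{againA}
As $L\to\infty$, $\sup_F|v_L(F)-v(F)|\to0$ in probability. The function $v$ is continuous, and $v(F)>0$ if and only if $F>F_c$.
\end{againA}

\begin{proof}
By \eqref{eq:psi} and Proposition \ref{prop:tail}, $0<\Psi(a)\le2da$ for $a>0$. Thus $v(F)>0$ exactly when $F>F_c$. The floor function is superadditive, so $\Psi(a+b)\ge\Psi(a)+\Psi(b)$. Hence $\Psi$ is strictly increasing, and its generalized inverse \eqref{eq:v} is continuous.

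Fix $F$ and an irrational $a\in(0,1)$, and let $T$ be the tree associated with $\sigma^F$. By Lemma \ref{lem:uniform} and Proposition \ref{prop:count}, in probability,
\[
\frac{|\sigma^F|-|\sigma_T|}{n}\longrightarrow F-\bar h+d-d\,\E\Big[\frac1\Lambda\Big]-\Psi(a)=F-F_c-\Psi(a).
\]
If $a<v(F)$, this limit is positive, and Proposition \ref{prop:tree} gives $\P(v_L(F)\ge a)\to1$. If $a>v(F)$, it is negative, and $\P(v_L(F)\le a)\to1$. As $v_L$ takes its values in $[0,1]$, we conclude that $v_L(F)\to v(F)$ in probability.

The functions $v_L$ are nondecreasing. The limit $v$ is continuous, equal to $0$ for $F\le F_c$, and equal to $1$ for $F\ge F_c+2d$. Convergence on finite grids therefore implies uniform convergence.
\end{proof}

\begin{againB}
As $f\downarrow0$, the velocity $v(F_c+f)$ satisfies \eqref{eq:exponents}.
\end{againB}

\begin{proof}
We have $v(F_c+f)=\sup\{a\in[0,1]:\Psi(a)\le f\}$, so it suffices to invert the behaviour of $\Psi$ near $0$.

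For $d=2,3$, Proposition \ref{prop:tail} and \eqref{eq:psi} give $\Psi(a)=a^{2/z+o(1)}$. Hence $v(F_c+f)=f^{z/2+o(1)}$, and $z_2/2=5/8$.

For $d=4$ they give $\Psi(a)\asymp a\,|\log a|^{-1/3}$. Hence $v(F_c+f)\asymp f\,|\log f|^{1/3}$.

For $d\ge5$, dominated convergence gives $\Psi(a)/a\to2d\,\P(\Lambda=\infty)$, and this limit is positive.
\end{proof}

\section{Concluding discussion}

The exponent comes from the rounding in the averaging system. Without the floor, $\Psi(a)$ would be $2da$ and the velocity would be linear in the force. With the floor, a cycle of the forest adds to the required force only when its length is at least $1/a$, the time a site takes to advance by one period. In high dimension a positive fraction of the edges close no cycle at all, and the linear law survives. In low dimension the long cycles are rare, so a small excess force produces a much larger velocity. The upper critical dimension of depinning is thus the largest dimension in which the uniform spanning forest is connected.

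Our results are about the automaton, and two neighbouring questions remain open. The first is whether the same exponents hold when the phases vary continuously in a smooth periodic potential, as universality predicts. The second concerns the sand pile obtained by dropping grains at random on an empty torus. Proposition \ref{prop:tree} still applies to it, but the associated tree is no longer uniform, and simulations indicate that even the threshold moves slightly \cite{FLW10}. We do not know whether its exponent in the plane is also $5/8$.

\appendix

\section{A distant wired boundary hardly affects a path}

We keep the notation of subsection \ref{ss:tail}. The constants $C$ depend only on $d$ and may change from line to line.

\begin{lemma}\label{lem:wired}
Every simple path $\gamma$ from $0$ to $e_1$ in $B_R$ satisfies
\[
\big(1-C(D(\gamma)/R)^d\big)\,\P(\gamma\subset\U)\le\P(\gamma\subset\U_R)\le\P(\gamma\subset\U).
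\]
\end{lemma}

\begin{proof}
Orient the edges of $\Z^d$ along the coordinate directions. In their $\ell^2$ space, let $\Pi$ be the orthogonal projection onto the closure of the gradients of finitely supported functions. Let $\Pi_R$ be the orthogonal projection onto the gradients of functions supported in $B_R$. Then $Q=\Pi-\Pi_R$ is also an orthogonal projection. Each vector in its range is the gradient of a function that is harmonic in $B_R$.

Let $Y$, $Y_R$ and $Q_\gamma$ be the $\gamma\times\gamma$ blocks of these three projections, so that $Y=Y_R+Q_\gamma$. By (U2),
\[
\P(\gamma\subset\U)=\det Y,\qquad\P(\gamma\subset\U_R)=\det Y_R>0 .
\]
As $Q_\gamma$ is positive semidefinite, the right inequality follows.

For the left one, put $s=\lceil D(\gamma)\rceil$ and $J=[-2s,2s]^d\cap\Z^d$. We may assume that $J\subset B_{R/2}$ and $R\ge16$, since otherwise the inequality is trivial for large $C$. Let $(\theta_i)$ be an orthonormal basis of the range of $Q$. Using $\log(1+t)\le t$ on eigenvalues, we get
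\begin{equation}\label{eq:trace}
\log\frac{\det Y}{\det Y_R}\le\operatorname{tr}(Y_R^{-1}Q_\gamma)=\sum_i\big\langle\theta_i|_\gamma,\,Y_R^{-1}\theta_i|_\gamma\big\rangle .
\end{equation}
The matrix $Y_R$ is the Gram matrix of the vectors $\Pi_R\mathbf 1_e$, for $e\in\gamma$. If $\zeta$ is in the range of $\Pi_R$, then $\langle\zeta|_\gamma,Y_R^{-1}\zeta|_\gamma\rangle$ is the squared norm of the projection of $\zeta$ onto their span. It is therefore at most $\|\zeta\|^2$.

Write $\theta_i=\nabla b_i$, where $b_i$ has mean zero on $J$. Let
\[
\chi(x)=\max\big(0,\min(1,2-\|x\|_\infty/s)\big).
\]
The vector $\zeta_i=\nabla(\chi b_i)$ is in the range of $\Pi_R$ and agrees with $\theta_i$ on $\gamma$. By the Poincar\'e inequality on the cube $J$,
\[
\|\zeta_i\|^2\le2\sum_{e\subset J}\theta_i(e)^2+\frac{C}{s^2}\sum_{x\in J}b_i(x)^2\le C\sum_{e\subset J}\theta_i(e)^2 .
\]
Summing over $i$, the right side of \eqref{eq:trace} is at most $C\sum_{e\subset J}Q(e,e)$.

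It remains to bound $Q(e,e)$ for an edge $e=(x,x+e_j)$ in $J$. The vector $\theta=Q\mathbf 1_e$ satisfies $\theta(e)=\|\theta\|^2=Q(e,e)$. The function $y\mapsto\theta(y,y+e_j)$ is harmonic in $B_{R-1}$. Express its value at $x$ through the exit distribution of the ball $x+B_\rho$, apply Jensen's inequality and (W4), and average over the integers $\rho\in[R/8,R/4]$. This gives $\theta(e)^2\le CR^{-d}\|\theta\|^2$, that is, $Q(e,e)\le CR^{-d}$.

Hence $\log(\det Y/\det Y_R)\le C(s/R)^d$. The left inequality follows from $s\le2D(\gamma)$ and $e^{-t}\ge1-t$.
\end{proof}

\end{document}
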